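\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\srank}{\operatorname{rank}^{\pm}}
\newcommand{\ind}{\operatorname{ind}_{\Z_2}}
\DeclareMathOperator{\VC}{VC}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Tr}{Tr}

\title{Explicit Matrices of Nearly Maximal Sign-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

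\begin{document}
\maketitle

\begin{abstract}
The sign-rank of a matrix with $N$ columns is at most $N$, and random matrices come within a constant factor of this bound. The known general lower bound methods stop at $\sqrt N$, unless the number of rows is exponential in a power of $N$. We give a method that reaches the trivial upper bound up to a logarithmic factor.

For every $\eps>0$ we construct an explicit $\mathrm{poly}(N)\times N$ matrix of sign-rank at least $N^{1-\eps}$. With $N^{O(\log\log N)}$ rows we obtain
\[
\text{sign-rank}\ \ge\ \frac{N}{100\log N}.
\]
Thus there is an explicit function, with $O(n\log n)$ input bits for Alice and $n$ for Bob, whose unbounded-error communication complexity is at least $n-\log n-O(1)$. Earlier methods cannot go beyond $n/2+O(1)$ for such a function. The method is a covering lemma: the rows of a matrix of sign-rank $d$ lie in $2N$ spherical caps of angular radius $\arccos(1/\sqrt d)$. It yields one lower bound for each moment $q\ge2$, and $q=2$ is Forster's theorem. It does not give new bounds on the sign-rank of square matrices.

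As an application, we show that an explicit function of $m$ variables requires $\Omega(m^2/\log^4m)$ gates as a threshold of exact threshold gates with unrestricted weights. The same proof gives a nearly $\log^2M$ lower bound on the blocky and spiky rank of explicit $M\times M$ matrices. We also show that the $k$-sparse parities have sign-rank $\binom nk^{1-o(1)}$ whenever $k=o(n)$, and we construct total matrices of bounded VC dimension and bounded $\Z_2$-index whose sign-rank is at least $N^{1-\eps}$.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

For $A\in\{-1,1\}^{M\times N}$, the sign-rank $\srank(A)$ is the least rank of a real matrix whose entries are nonzero and have the signs prescribed by $A$. Its logarithm equals the unbounded-error communication complexity of $A$ up to an additive constant \cite{PS86}. In learning theory it is the number of features that linear classifiers need in order to represent a concept class. We think of $M\ge N$, so that $N$ is the trivial upper bound. Alon, Frankl and R\"odl \cite{AFR85} showed by counting that almost all such matrices have sign-rank $\Omega(N)$. Forster \cite{For02} proved that Hadamard matrices have sign-rank at least $\sqrt N$, and Alon, Moran and Yehudayoff \cite{AMY16} drew attention to the lack of explicit matrices that do significantly better.

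Allowing polynomially many rows, or even quasi-polynomially many, does not help any of the known general methods. The VC dimension is at most $\log M$. The method of monochromatic rectangles gives $O(\log N)$ \cite{APP05,HHP22}. Forster's method and its refinements \cite{FKL01,RS10,HHP22} give $O(\sqrt N)$ for every $M$; in particular, every matrix with $N$ columns can be realized with margin $1/\sqrt N$.

Recently Frick, Hosseini and Vasileuski \cite{FHV26} added a topological method to this list. They attach a free $\Z_2$-complex $S(A)$ to a matrix, prove that $\srank(A)\ge\ind(S(A))+1$, and use this to determine the sign-rank of Gap Hamming Distance asymptotically. They also asked whether the index is always $O(\log M\log N)$, and pointed out that strong lower bounds would then need other tools. This upper bound has since been proved \cite{FHM26}. So the following basic question was out of reach of all four methods.
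\begin{center}
\emph{Can an explicit matrix with polynomially many rows have\\ sign-rank close to the trivial upper bound?}
\end{center}

We show that it can. The gain from $\sqrt N$ to nearly $N$ also changes how a sign-rank bound can be used. To contradict Forster's bound, one has to save a square root in the rank. To contradict ours, it is enough to save a polylogarithmic factor. We use this to prove new lower bounds for depth-two threshold circuits.

Our matrices are rectangular. We do not construct $N\times N$ matrices of sign-rank $N^{1-o(1)}$, and Section~\ref{sec:conclusion} explains why the present method cannot do so.

Throughout, logarithms are to base $2$. A family of matrices is \emph{explicit} if an entry can be computed in time polynomial in the length of its row and column indices.

\subsection{The main framework}

Say that $\xi\in\R^N$ \emph{dominates} row $x$ of $A$ if $A_{xy}\xi_y\ge1$ for every column $y$. The main example is the row itself. Everything in this paper rests on the following lemma.

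\begin{lemma}[Main lemma 1]\label{lem:cover}
Let $A\in\{-1,1\}^{M\times N}$ have sign-rank $d$. There are vectors $p_1,\dots,p_N\in\R^N$ with $\|p_j\|_2^2=d/N$ such that every $\xi$ that dominates a row of $A$ satisfies
\[
\max_j|\ip{p_j}{\xi}|\ge1
\qquad\text{and}\qquad
\sum_{j=1}^N|\ip{p_j}{\xi}|^q\ge\frac Nd\quad\text{for all }q\ge1 .
\]
\end{lemma}

Geometrically, every row makes an angle of at most $\arccos(1/\sqrt d)$ with one of the $2N$ vectors $\pm p_j$. For a uniformly random sign vector and a fixed $j$, this is a deviation of $\sqrt{N/d}$ standard deviations. The counting argument of \cite{AFR85} takes a union bound over exponentially many realizations. Lemma~\ref{lem:cover} reduces the problem to a union bound over $N$ linear forms, and this needs very little randomness.

\begin{corollary}[Main inequalities]\label{cor:main}
Let $A\in\{-1,1\}^{M\times N}$, and let $\xi$ be a random vector that always dominates some row of $A$.
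\begin{enumerate}
\item[(a)] If $\Pr\big[|\ip p\xi|>\tau\|p\|_2\big]<1/N$ for every $p\in\R^N$, then
\[
\srank(A)\ge N/\tau^2 .
\]
\item[(b)] If $q\ge2$ and $\big(\E|\ip p\xi|^q\big)^{1/q}\le\Lambda\|p\|_2$ for every $p\in\R^N$, then
\[
\srank(A)\ge\big(N/\Lambda^2\big)^{q/(q+2)} .
\]
\end{enumerate}
\end{corollary}

For $q=2$ and a uniformly random row, $\Lambda=\|A\|/\sqrt M$, where $\|A\|$ is the spectral norm. Part (b) is then Forster's bound $\sqrt{MN}/\|A\|$. For $q>2$ the hypothesis is Rudin's $\Lambda(q)$ condition \cite{Rud60}, and the exponent tends to $1$ as $q$ grows.

The proof of Lemma~\ref{lem:cover} is short. It starts from Forster's isotropic position, as his proof does. It then measures the orthogonal projection of a row in $\ell_\infty$ or $\ell_q$, where Forster's argument uses $\ell_2$. Least-squares dual certificates play a similar role in compressed sensing \cite{CRT06}.

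\subsection{Main application: explicit matrices}

\begin{theorem}[Main application]\label{thm:main}
Let $N=2^n$.
\begin{enumerate}
\item[(i)] For every $0<\eps\le1/2$ and all sufficiently large $n$, there is an explicit sign matrix with $N$ columns, $N^{O(\log(1/\eps))}$ rows, and sign-rank at least $N^{1-\eps}$.
\item[(ii)] For every $n\ge2$ there is an explicit sign matrix $G_n$ with $N$ columns and $N^{O(\log\log N)}$ rows such that
\[
\srank(G_n)\ge\frac{N}{100\log N}.
\]
Moreover, every submatrix of $G_n$ with $N'$ columns and more than a $1/N$ fraction of the rows has sign-rank at least $N'/(100\log N)$.
\end{enumerate}
\end{theorem}

In the communication problem $G_n$, Alice holds $O(n\log n)$ bits and Bob holds $n$ bits. Every private-coin protocol that is correct with probability above $1/2$ on each input must communicate $n-\log n-O(1)$ bits. So sending all of Bob's input is optimal up to an additive $\log n+O(1)$.

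As a warm-up, Section~\ref{sec:weak} shows that dual BCH codes give sign-rank $\Omega_k(N^{k/(k+1)})$ with $N^k$ rows. For Theorem~\ref{thm:main}(ii) we need the following tail bound.

\begin{lemma}[Main lemma 2]\label{lem:tail}
If $a$ is a uniformly random row of $G_n$, then for every $p\in\R^N$,
\[
\Pr\big[|\ip pa|>10\sqrt n\,\|p\|_2\big]\le N^{-2}.
\]
\end{lemma}

\paragraph{Proof idea of Lemma~\ref{lem:tail}.}
A row hashes the $N$ columns into about $N^{1/2}$ buckets with random signs, hashes those into about $N^{1/4}$ buckets, and so on. The domains shrink, so each round can afford more independence than the last for the same $O(n)$ random bits. One round almost preserves the $\ell_2$ norm of $p$, except for a few collisions between large coordinates. We remove those coordinates and measure them in $\ell_1$, where hashing can do no harm.

This construction follows known ideas. One round is the CountSketch map \cite{CCF04}. Gradually increasing independence was used by Kane, Meka and Nelson \cite{KMN11}, by Celis, Reingold, Segev and Wieder \cite{CRSW13}, and by Gopalan, Kane and Meka \cite{GKM18}. The generator for half-spaces in \cite{GKM18} gives a comparable tail bound with $N^{O((\log\log N)^2)}$ rows. We give a direct proof for the version that we need.

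\subsection{Threshold circuits and blocky rank}

An \emph{exact threshold gate} tests whether a real linear function of the input bits equals a given value. Polynomial-size thresholds of such gates compute the same functions as polynomial-size depth-two threshold circuits \cite{HP10}, and superpolynomial lower bounds for this class are a well-known open problem. Chattopadhyay and Mande \cite{CM22} showed that small circuits of this kind can have exponential sign-rank, which blocks the usual way of applying Forster's theorem. For functions of $m$ variables in $\mathsf P$, the best bound on the number of gates that we know of is the $\Omega(m^{3/2}/\log^3m)$ bound of Kane and Williams \cite{KW16}. Their bound also allows general threshold gates on the bottom layer. Larger bounds are known for functions in $\mathsf E^{\mathsf{NP}}$; see for example \cite{ACW16}.

\begin{theorem}\label{thm:circuit}
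There is a polynomial-time computable Boolean function of $m$ variables such that every threshold of exact threshold gates that computes it, with arbitrary real weights on both layers, has $\Omega(m^2/\log^4m)$ gates.
\end{theorem}

We prove a more general statement about matrices. A real matrix is \emph{spiky} \cite{HMR26} if it has the form
\[
B(x,y)=\alpha(x)\,\beta(y)\,\one[\varphi(x)=\psi(y)]
\]
for arbitrary real functions $\alpha,\beta$ and arbitrary labelings $\varphi,\psi$. It is \emph{blocky} \cite{HHH23,AY24} if $\alpha=\beta=1$. The spiky rank of a matrix is the least number of spiky matrices of which it is a linear combination, and the blocky rank is defined in the same way.

\begin{theorem}\label{thm:spiky}
Suppose that $G_n=\sign(R+B_1+\dots+B_s)$, where the $B_i$ are spiky and $R$ has rank at most $2^{n/4}$. Then $s=\Omega(n^2/\log^2n)$.
\end{theorem}

Repeating the columns of $G_n$ gives explicit $M\times M$ matrices whose blocky rank and spiky rank are $\Omega(\log^2M/(\log\log M)^4)$, even when only the signs have to be represented. The earlier explicit lower bounds that we know of are $O(\log M)$ \cite{AY24,HMR26}.

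\subsection{Separation results}

\paragraph{Separating Forster's bound and sign-rank.}
Let $\mathrm{PAR}_{n,k}$ have a row for each $z\in\{-1,1\}^n$, a column for each $k$-set $S\subseteq[n]$, and entries $\prod_{i\in S}z_i$. Its sign-rank is the number of features that linear classifiers need for the $k$-sparse parities. Parities are a standard test case for kernel methods. Lower bounds that are nearly linear in the size of the class are known for the square loss, and there are also bounds that assume a limit on the weights \cite{KMS20,DM20}. When only the signs matter, Forster's theorem gives $\binom nk^{1/2}$. We show that the obvious feature map is nearly optimal in this case too.

\begin{proposition}\label{prop:parity}
For $1\le k\le n$,
\[
\frac{\binom nk}{\big(2e\ln(en/k)\big)^k}\ \le\ \srank(\mathrm{PAR}_{n,k})\ \le\ \binom nk .
\]
In particular, $\srank(\mathrm{PAR}_{n,k})=\binom nk^{1-o(1)}$ whenever $k=o(n)$.
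\end{proposition}

\paragraph{Separating VC dimension and $\Z_2$-index from sign-rank.}
Counting arguments give matrices of bounded VC dimension and sign-rank $N^{1-\eps}$ \cite{BES02,AMY16}. The bounds proved for the explicit examples in \cite{FKL01,AMY16} are below $\sqrt N$. Frick, Hosseini and Vasileuski asked whether the sign-rank of a total matrix is bounded in terms of its $\Z_2$-index. Blondal, Hatami, Hatami, Lalov and Tretiak \cite{BHH26} answered this in the negative using projective planes. We obtain one explicit family for which both separations are nearly as large as possible in terms of the number of columns.

\begin{proposition}\label{prop:index}
For every $k\ge3$ and infinitely many $N$, there is an explicit $N^{2k}\times N$ total sign matrix $A$ with
\[
\VC(A)\le2k^2,\qquad \ind(S(A))<4k^2,\qquad \srank(A)\ge\tfrac1k\,N^{1-3/(k+1)} .
\]
\end{proposition}

\subsection{Paper organization}

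Section~\ref{sec:background} states the known results that we use. Section~\ref{sec:framework} proves the covering lemma and the main inequalities, and Section~\ref{sec:explicit} constructs the matrices of Theorem~\ref{thm:main}. The circuit lower bound is in Section~\ref{sec:circuits}, and the separations are in Section~\ref{sec:separations}. Section~\ref{sec:conclusion} discusses the limits of the method.

\section{Background}\label{sec:background}

\subsection{Sign-rank}

A matrix $A\in\{-1,1\}^{M\times N}$ has sign-rank at most $d$ if and only if there are vectors $u_x,v_y\in\R^d$ with $A_{xy}\ip{u_x}{v_y}>0$ for all $x,y$. These inequalities survive small perturbations and positive rescalings of the vectors. They also survive the substitution $v_y\mapsto Tv_y$, $u_x\mapsto(T^{-1})^{\mathsf T}u_x$ for any invertible $T$.

\begin{theorem}[Forster \cite{For02}]\label{thm:forster}
Let $N\ge d$, and let $v_1,\dots,v_N\in\R^d$ be such that every $d$ of them are linearly independent. There is an invertible matrix $T$ such that the unit vectors $\hat v_y=Tv_y/\|Tv_y\|_2$ satisfy
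\[
\sum_{y=1}^N\hat v_y\hat v_y^{\mathsf T}=\frac Nd\,I_d .
\]
\end{theorem}

\subsection{Limited independence and moments}

Random variables are \emph{$t$-wise independent} if every subfamily of at most $t$ of them is independent. The values of a uniformly random polynomial of degree less than $t$ over $\F_{2^b}$ are uniform and $t$-wise independent. Such a polynomial is described by $tb$ bits and can be evaluated in time $\mathrm{poly}(t,b)$.

Suppose that an expression is a sum of terms, each depending on at most $t$ of the variables. Then its expectation is the same under $t$-wise independence as under full independence. We combine this observation with two standard inequalities.

\begin{fact}[Khintchine]\label{fact:khintchine}
If $a_1,\dots,a_N$ are $2k$-wise independent uniform signs and $p\in\R^N$, then
\[
\E\ip pa^{2k}\le(2k-1)!!\,\|p\|_2^{2k}\le k^k\|p\|_2^{2k}.
\]
\end{fact}

\begin{fact}[Bonami; see {\cite[Theorem 9.21]{OD14}}]\label{fact:bonami}
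If $Z$ is a real polynomial of degree at most $k$ in independent uniform signs and $q\ge2$, then
\[
\big(\E|Z|^q\big)^{1/q}\le(q-1)^{k/2}\big(\E Z^2\big)^{1/2}.
\]
\end{fact}

\subsection{The sign complex}

This subsection is needed only for Proposition~\ref{prop:index}. The sign complex $S(A)$ of \cite{FHV26} has two vertices $y^+,y^-$ for each column $y$, and an involution that exchanges them. Each row $x$ contributes the face $\{y^+:A_{xy}=1\}\cup\{y^-:A_{xy}=-1\}$, its image under the involution, and all their subsets. For a free $\Z_2$-complex $K$, the index $\ind(K)$ is the least $t$ for which there is a continuous equivariant map from $K$ to the antipodal sphere $\mathbb S^t$.

We use three standard facts from \cite{Mat03}. An equivariant map $K\to L$ implies $\ind(K)\le\ind(L)$. Every free $\Z_2$-complex satisfies $\ind(K)\le\dim K$. Finally, an equivariant order-preserving map from the nonempty faces of $K$ to a finite poset induces an equivariant map from $K$ to the complex of chains of that poset.

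\section{The covering framework}\label{sec:framework}

\subsection{Rows of a matrix of small sign-rank lie in few caps}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Put $\delta=d/N$, and take a realization $u_x,v_y\in\R^d$ of $A$. Perturb the $v_y$ into general position and apply Theorem~\ref{thm:forster}. We may then assume that the $v_y$ are unit vectors, and that the $N\times d$ matrix $V$ with rows $v_y^{\mathsf T}$ satisfies $V^{\mathsf T}V=\delta^{-1}I_d$.

Define $P=\delta VV^{\mathsf T}$. This matrix is symmetric, and it satisfies $PV=V$ and $P^2=P$. Let $p_j$ be its $j$th column. Since $P_{jy}=\delta\ip{v_j}{v_y}$, we have
\[
\|p_j\|_2^2=P_{jj}=\delta\qquad\text{and}\qquad\|p_j\|_\infty\le\delta .
\]

Let $\xi$ dominate row $x$, and put $f=Vu_x$. Then $Pf=f$, and $f_y$ is nonzero with sign $A_{xy}$. So $f_y\xi_y\ge|f_y|$ for every $y$, and
\begin{equation}\label{eq:key}
\|f\|_1\le\ip f\xi=\ip{Pf}{\xi}=\ip{f}{P\xi}\le\sum_j|f_j|\,|\ip{p_j}{\xi}| .
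\end{equation}
The numbers $\pi_j=|f_j|/\|f\|_1$ form a probability distribution, and \eqref{eq:key} says that
\[
\sum_j\pi_j|\ip{p_j}{\xi}|\ge1 .
\]
This proves the first assertion.

For the second, note that $|f_j|=|\ip{p_j}{f}|\le\delta\|f\|_1$, so $\pi_j\le\delta$. By Jensen's inequality,
\[
1\le\sum_j\pi_j|\ip{p_j}{\xi}|^q\le\delta\sum_j|\ip{p_j}{\xi}|^q .\qedhere
\]
\end{proof}

\subsection{Lower bounds from tails and moments}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $d=\srank(A)$, and take $p_1,\dots,p_N$ from Lemma~\ref{lem:cover}. These vectors do not depend on $\xi$.

\medskip\noindent
\textbf{Part (a).} By a union bound over $j$, some outcome $\xi$ satisfies $|\ip{p_j}\xi|\le\tau\sqrt{d/N}$ for all $j$. Lemma~\ref{lem:cover} then gives $\tau\sqrt{d/N}\ge1$.

\medskip\noindent
\textbf{Part (b).} Taking expectations in the second assertion of Lemma~\ref{lem:cover} gives
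\[
\frac Nd\le N\Lambda^q\Big(\frac dN\Big)^{q/2}.
\]
This rearranges to $d^{(q+2)/2}\ge(N/\Lambda^2)^{q/2}$.
\end{proof}

\section{Main application: explicit matrices}\label{sec:explicit}

\subsection{Weaker bound via dual BCH codes}\label{sec:weak}

Let $N=2^n$, and let $\Tr\colon\F_N\to\F_2$ be the trace. Define a matrix with rows $x\in\F_N^k$ and columns $y\in\F_N\setminus\{0\}$ by
\[
H_k(x,y)=(-1)^{\Tr(x_1y+x_2y^3+\dots+x_ky^{2k-1})}.
\]
For $k=1$ this is the Hadamard matrix with one column removed.

\begin{theorem}[Weak bound]\label{thm:weak}
If $2k<N$, then $\srank(H_k)\ge\big((N-1)/k\big)^{k/(k+1)}$.
\end{theorem}

\begin{proof}
By the BCH bound, the entries of a uniformly random row are $2k$-wise independent uniform signs; see \cite{ABI86}. By Fact~\ref{fact:khintchine}, Corollary~\ref{cor:main}(b) applies with $q=2k$ and $\Lambda^2=k$.
\end{proof}

This already gives sign-rank $N^{1-\eps}$ with $N^{O(1/\eps)}$ rows, and sign-rank $\Omega(N/\log N)$ with $N^{\log N}$ rows. We now reduce the exponent in the number of rows exponentially. Section~\ref{sec:circuits} depends on this reduction.

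\subsection{Strong bound via iterated hashing}\label{sec:strong}

Let $U$ be a finite set. Maps $h\colon U\to[K]$ and $\sigma\colon U\to\{-1,1\}$ define a linear map $\Phi\colon\R^U\to\R^K$ by
\[
(\Phi v)_z=\sum_{y:\,h(y)=z}\sigma(y)v_y .
\]
It always satisfies $\|\Phi v\|_1\le\|v\|_1$. The next lemma describes its effect on the $\ell_2$ norm, and is proved in Section~\ref{sec:round}.

\begin{lemma}[One round]\label{lem:round}
Let $r,K$ be positive integers with $2^{11}r^2\le K^{1/16}$. Suppose that the pairs $(h(y),\sigma(y))$, $y\in U$, are $64r$-wise independent and uniform in $[K]\times\{-1,1\}$. Then for every $v\in\R^U$, with probability at least $1-2K^{-r/2}$, we can write $\Phi v=v'+v''$ with
\[
\|v'\|_1\le\sqrt r\,\|v\|_2\qquad\text{and}\qquad\|v''\|_2\le(1+K^{-1/32})\|v\|_2 .
\]
\end{lemma}

\paragraph{Construction.}
Put
\[
b_i=\lceil n/2^i\rceil,\qquad r_i=\lceil6n/b_i\rceil,\qquad b_{\min}=176+32\log n .
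\]
Let $J$ be the largest $i\ge1$ with $b_i\ge b_{\min}$, and let $J=0$ if there is none. Then $J\le\log n$ and $b_J<2b_{\min}$. For $1\le i\le J$ we have
\begin{equation}\label{eq:parameters}
r_i\le7n/b_i\le n,\qquad 2^{11}r_i^2\le2^{b_i/16},\qquad b_{i-1}\ge\tfrac32b_i .
\end{equation}

For $1\le i\le J$, the seed of round $i$ is a polynomial of degree less than $64r_i$ over the field with $2^{b_{i-1}}$ elements. We identify this field with $\{0,1\}^{b_{i-1}}$. The first $b_i$ bits of the value of the polynomial define a map
\[
h_i\colon\{0,1\}^{b_{i-1}}\to\{0,1\}^{b_i},
\]
and the next bit defines $\sigma_i\colon\{0,1\}^{b_{i-1}}\to\{-1,1\}$. This seed has $64r_ib_{i-1}=O(n)$ bits.

Given a column $y\in\{0,1\}^n$, put $y_0=y$ and $y_i=h_i(y_{i-1})$. For $0\le j\le J$, let $x$ consist of the seeds of the first $j$ rounds, and define
\[
G_{n,j}(x,y)=\prod_{i=1}^j\sigma_i(y_{i-1}).
\]
This matrix has $N^{O(j)}$ rows.

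For $G_n$ we add one more seed $x_*$. It is a polynomial of degree less than $4n$ over the field with $2^{b_J}$ elements, and the first bit of its value defines $\sigma_*\colon\{0,1\}^{b_J}\to\{-1,1\}$. Set
\[
G_n\big((x,x_*),y\big)=G_{n,J}(x,y)\,\sigma_*(y_J).
\]
A row index of $G_n$ has $O(Jn)+4nb_J=O(n\log n)$ bits. An entry of any of these matrices is computed by at most $J+1$ polynomial evaluations, so the matrices are explicit.

Let $\Phi_i$ be the linear map defined by $h_i$ and $\sigma_i$. By induction on $j$, for $p\in\R^N$ and $z\in\{0,1\}^{b_j}$,
\begin{equation}\label{eq:compose}
(\Phi_j\cdots\Phi_1p)_z=\sum_{y:\,y_j=z}G_{n,j}(x,y)\,p_y .
\end{equation}

\begin{claim}\label{clm:rounds}
Let $\|p\|_2=1$ and $0\le j\le J$. With probability at least $1-2jN^{-3}$ over the seeds,
\[
\Phi_j\cdots\Phi_1p=w+v\qquad\text{with}\qquad\|w\|_1\le4\sqrt n,\quad\|v\|_2\le2 .
\]
\end{claim}

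\begin{proof}
Start with $w^{(0)}=0$ and $v^{(0)}=p$. The vector $v^{(i-1)}$ will depend only on the first $i-1$ seeds. So by \eqref{eq:parameters} we can apply Lemma~\ref{lem:round} to it in round $i$, with $K=2^{b_i}$ and $r=r_i$. The failure probability is at most $2\cdot2^{-b_ir_i/2}\le2N^{-3}$. On success, write $\Phi_iv^{(i-1)}=v'+v''$ and put
\[
w^{(i)}=\Phi_iw^{(i-1)}+v',\qquad v^{(i)}=v'' .
\]

Suppose that all $j$ rounds succeed. Since $2^{-b_i/32}\le1/(32n)$, every $v^{(i)}$ has norm at most $(1+\frac1{32n})^J\le2$. The maps $\Phi_i$ do not increase the $\ell_1$ norm, so \eqref{eq:parameters} gives
\[
\|w^{(j)}\|_1\le2\sum_{i=1}^j\sqrt{\frac{7n}{b_i}}\le2\sqrt{\frac{7n}{176}}\sum_{\ell\ge0}\Big(\frac23\Big)^{\ell/2}\le4\sqrt n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
We may assume that $\|p\|_2=1$. By \eqref{eq:compose},
\[
\ip pa=\ip{\Phi_J\cdots\Phi_1p}{\sigma_*}.
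\]
Fix seeds for the first $J$ rounds for which Claim~\ref{clm:rounds} gives a decomposition $w+v$. Then $|\ip w{\sigma_*}|\le4\sqrt n$ always. The signs $\sigma_*$ are $4n$-wise independent. Fact~\ref{fact:khintchine} with $k=2n$ and Markov's inequality give
\[
\Pr\Big[|\ip v{\sigma_*}|>2\sqrt{2n}\,\|v\|_2\Big]\le2^{-4n}.
\]
Outside this event, $|\ip pa|\le4\sqrt n+4\sqrt{2n}<10\sqrt n$. The total failure probability is at most $(2J+1)N^{-3}\le N^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Part (i).} Let $j=\lceil\log(1/\eps)\rceil+1$. For large $n$ we have $j\le J$ and $b_j\le\eps n/2+1$. Let $a$ be a random row of $G_{n,j}$, and let $\|p\|_2=1$. By \eqref{eq:compose}, $\ip pa$ is the sum of the $2^{b_j}$ coordinates of $\Phi_j\cdots\Phi_1p$. So by Claim~\ref{clm:rounds} and Cauchy--Schwarz, for large $n$,
\[
|\ip pa|\le4\sqrt n+2\cdot2^{b_j/2}\le N^{\eps/2}
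\]
except with probability $2jN^{-3}<1/N$. Corollary~\ref{cor:main}(a) gives $\srank(G_{n,j})\ge N^{1-\eps}$.

\medskip\noindent
\textbf{Part (ii).} Consider a submatrix of $G_n$ with $N'$ columns and more than a $1/N$ fraction of the rows. Let $a'$ be a uniformly random row of this submatrix. Given $p\in\R^{N'}$, extend it by zeros and apply Lemma~\ref{lem:tail}. This gives
\[
\Pr\big[|\ip p{a'}|>10\sqrt n\,\|p\|_2\big]<N\cdot N^{-2}\le1/N' .
\]
By Corollary~\ref{cor:main}(a), the submatrix has sign-rank at least $N'/(100n)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:round}}\label{sec:round}

We may assume that $\|v\|_2=1$. Call $y$ \emph{heavy} if $|v_y|>K^{-1/8}$. The set $H$ of heavy coordinates has size at most $K^{1/4}$. Fix an order on $H$, and call $y\in H$ a \emph{repeat} if $h(y)=h(y')$ for some earlier $y'\in H$.

\medskip\noindent
\emph{Step 1: there are few repeats.}
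Suppose that there are at least $r$ repeats. Then there are $y_1<\dots<y_r$ and $y_i'<y_i$ in $H$ with $h(y_i)=h(y_i')$ for all $i$. For a fixed choice of these elements, reveal their at most $2r$ hash values in increasing order. Each $h(y_i)$ must equal a value that is already known, so the probability is $K^{-r}$. There are at most $|H|^{2r}\le K^{r/2}$ choices. Hence there are fewer than $r$ repeats, except with probability $K^{-r/2}$.

\medskip\noindent
\emph{Step 2: the other collisions contribute little.}
Fix a set $T\subseteq H$. Let $\mathcal E$ be the set of unordered pairs of distinct elements of $U\setminus T$ that are not both heavy. Define
\[
Z_T=2\sum_{\{y,y'\}\in\mathcal E}v_yv_{y'}\,\sigma(y)\sigma(y')\,\one[h(y)=h(y')],
\qquad
W=\sum_{\{y,y'\}\in\mathcal E}v_y^2v_{y'}^2\,\one[h(y)=h(y')].
\]
Put $q=32r$. Each term in the expansion of $Z_T^q$ involves at most $64r$ coordinates. So in estimating $\E Z_T^q$ we may assume that $h$ and $\sigma$ are fully independent.

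For fixed $h$, the variable $Z_T$ has degree two in the signs, and its second moment is $4W$. By Fact~\ref{fact:bonami},
\[
\E Z_T^q\le(2q)^q\,\E W^{q/2}.
\]

Expand $W^{q/2}$ as a sum over sequences of $q/2$ pairs, and add the pairs one at a time. Each pair has weight $v_y^2v_{y'}^2\le K^{-1/4}$, and the weights sum to at most $1$. If the new pair contains a coordinate that has not appeared before, the probability that all pairs collide is multiplied by $1/K$. The earlier pairs cover fewer than $q$ coordinates, so there are at most $q^2/2$ other choices for the new pair. Therefore
\[
\E W^{q/2}\le\Big(\frac1K+\frac{q^2}2K^{-1/4}\Big)^{q/2}\le\big(q^2K^{-1/4}\big)^{q/2}.
\]

Since $2q^2=2^{11}r^2\le K^{1/16}$, we obtain
\[
\E Z_T^q\le\big(2q^2K^{-1/8}\big)^q\le K^{-q/16}.
\]
As $q$ is even, Markov's inequality gives $\Pr[Z_T>K^{-1/32}]\le K^{-q/32}=K^{-r}$. The number of sets $T\subseteq H$ with $|T|<r$ is at most $(|H|+1)^r\le K^{r/2}$. So, except with probability $K^{-r/2}$, we have $Z_T\le K^{-1/32}$ for all of these sets simultaneously.

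\medskip\noindent
\emph{Step 3: the decomposition.}
Suppose that the conclusions of Steps 1 and 2 hold, and let $T$ be the set of repeats. Put
\[
v'=\Phi(v\one_T),\qquad v''=\Phi(v\one_{U\setminus T}).
\]
Then $\|v'\|_1\le\|v\one_T\|_1\le\sqrt r$. No two heavy coordinates outside $T$ collide, so
\[
\|v''\|_2^2=\|v\one_{U\setminus T}\|_2^2+Z_T\le1+K^{-1/32}.
\]
This proves the lemma.\qed

\section{Threshold circuits and blocky rank}\label{sec:circuits}

A single spiky matrix can have full rank, so we pass to a submatrix. Once the columns are restricted to a subcube, a block that misses the subcube costs nothing. Blocks that meet it in many columns are few, so together they have small rank. Only blocks that meet the subcube in a small nonempty set are a problem. The next claim shows that each block does this for only a few of the possible dimensions of the subcube.

For $z\in\{0,1\}^n$ and $0\le\ell\le n$, let $Y_{z,\ell}$ be the set of the $2^\ell$ strings that agree with $z$ in the first $n-\ell$ coordinates.

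\begin{claim}\label{clm:scales}
Let $C\subseteq\{0,1\}^n$ and $K\ge1$. For a uniformly random $z$, the expected number of $\ell$ with $1\le|C\cap Y_{z,\ell}|\le K$ is at most $\log K+3$.
\end{claim}

\begin{proof}
Reveal the bits of $z$ one at a time, so that $\ell$ decreases from $n$. Condition on the bits revealed up to the first time that $|C\cap Y_{z,\ell}|\le K$. Each further bit halves the expected size of the intersection. After $j$ more bits, the intersection is therefore nonempty with probability at most $\min(1,K2^{-j})$. The sum of these bounds over $j\ge0$ is at most $\log K+3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spiky}]
We may assume that $n$ is large and $s\le n^2$. Write
\[
B_i(x,y)=\alpha_i(x)\beta_i(y)\one[\varphi_i(x)=\psi_i(y)],
\qquad
C_i(x)=\{y:\psi_i(y)=\varphi_i(x)\}.
\]
Thus $C_i(x)$ is either empty or a level set of $\psi_i$.

\medskip\noindent
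\emph{Step 1: choosing the columns.}
Given a subcube $Y$, call $i$ \emph{critical} for row $x$ if $1\le|C_i(x)\cap Y|\le n^5$. Let $c(x)$ be the number of critical indices. Choose $Y=Y_{z,\ell}$ with $z$ uniform and $\ell$ uniform in $\{\lceil n/2\rceil,\dots,n\}$. There are at least $n/2$ values of $\ell$. By Claim~\ref{clm:scales} and averaging, we can fix $Y$ so that
\[
N':=|Y|\ge2^{n/2}
\qquad\text{and}\qquad
\E_x\,c(x)\le\bar c:=\frac{2s(5\log n+3)}n .
\]

\medskip\noindent
\emph{Step 2: choosing a subspace.}
Independently for each $i$, sample $u=\lceil N'/n^4\rceil$ uniform points of $Y$ with replacement. \emph{Keep} every level set of $\psi_i$ that contains one of these points. Let $L\subseteq\R^Y$ be spanned by the restrictions to $Y$ of the rows of $R$ and of the vectors $\beta_i\one_C$, where $C$ is a kept level set of $\psi_i$. For every outcome of the sampling,
\[
\dim L\le2^{n/4}+su\le2^{n/4}+\frac{2N'}{n^2}<\frac{N'}{100n}.
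\]

\medskip\noindent
\emph{Step 3: choosing the rows.}
Say that row $x$ \emph{survives} if, for every $i$, the set $C_i(x)$ misses $Y$ or is kept. In that case, row $x$ of $R+\sum_iB_i$, restricted to $Y$, lies in $L$. So the surviving rows and the columns in $Y$ form a submatrix of $G_n$ of sign-rank less than $N'/(100n)$. By Theorem~\ref{thm:main}(ii), the fraction of surviving rows is at most $2^{-n}$ for every outcome.

On the other hand, a level set with $t\ge1$ points in $Y$ is kept with probability
\[
1-(1-t/N')^u\ge1-e^{-t/n^4}.
\]
This is always at least $1/(2n^4)$, and it is at least $1-e^{-n}$ when $t>n^5$. By independence over $i$, row $x$ survives with probability at least
\[
(1-e^{-n})^s(2n^4)^{-c(x)}\ge\tfrac12(2n^4)^{-c(x)}.
\]
By Jensen's inequality, the expected fraction of surviving rows is at least $\frac12(2n^4)^{-\bar c}$.

Comparing the two bounds gives $\bar c\,(4\log n+1)\ge n-1$. That is,
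\[
s\ge\frac{n(n-1)}{2(5\log n+3)(4\log n+1)} .\qedhere
\]
\end{proof}

This proof needs a nearly maximal sign-rank bound. With a bound of $\sqrt{N'}$, all intersections of size up to about $\sqrt{N'}$ would have to be treated as critical. Claim~\ref{clm:scales} would then save only a constant factor.

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
Regard $G_n$ as a Boolean function of the $O(n\log n)$ bits of its row index $x$ and column index $y$. Given $m$, choose $n=\Theta(m/\log m)$ so that there are at most $m$ such bits, and ignore the remaining variables. In a circuit for this function, set the ignored variables to $0$.

An exact threshold gate $\one[\ip wx+\ip{w'}y=\theta]$ is a blocky matrix, with $\varphi(x)=\theta-\ip wx$ and $\psi(y)=\ip{w'}y$. Any real multiple of it is spiky. Shift the threshold of the top gate slightly so that ties never occur, and let $R$ be the resulting constant term. By Theorem~\ref{thm:spiky}, the number of bottom gates is $\Omega(n^2/\log^2n)=\Omega(m^2/\log^4m)$.
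\end{proof}

\section{Separations}\label{sec:separations}

\subsection{Forster's bound vs.\ sign-rank}

The columns of $\mathrm{PAR}_{n,k}$ are orthogonal, so Forster's bound for this matrix is exactly $\binom nk^{1/2}$.

\begin{proof}[Proof of Proposition~\ref{prop:parity}]
The upper bound is the number of columns, $N=\binom nk$. For the lower bound, let $a$ be a uniformly random row. Then
\[
\ip pa=\sum_Sp_S\prod_{i\in S}z_i
\]
is a polynomial of degree at most $k$ in independent signs, and its second moment is $\|p\|_2^2$. By Fact~\ref{fact:bonami}, Corollary~\ref{cor:main}(b) applies for every $q\ge2$ with $\Lambda^2=(q-1)^k$.

Take $q=2\ln(en/k)\ge2$. Since $N\le(en/k)^k$, we have $N^{2/q}\le e^k$. Hence
\[
\srank(\mathrm{PAR}_{n,k})\ge\frac{N^{1-2/q}}{(q-1)^k}\ge\frac N{(eq)^k}.
\]
Finally, $N\ge(n/k)^k$, so $(eq)^k=N^{o(1)}$ when $n/k\to\infty$.
\end{proof}

\subsection{VC dimension and index vs.\ sign-rank}

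\paragraph{Construction.}
Let $Q\ge2$ be a power of $2$, let $N=Q^k$, and let $\Tr\colon\F_N\to\F_Q$ be the trace. The rows of $A$ are the polynomials $g$ over $\F_N$ of degree less than $2k$, and the columns are the points $y\in\F_N$. Put
\[
A_{gy}=\begin{cases}1&\text{if }\Tr(g(y))=0,\\-1&\text{otherwise.}\end{cases}
\]
The rows form a vector space of dimension $D=2k^2$ over $\F_Q$. Each column $y$ defines a nonzero linear functional $\ell_y(g)=\Tr(g(y))$ on this space.

\begin{proof}[Proof of Proposition~\ref{prop:index}]
\textbf{Sign-rank.} For a uniformly random $g$, let
\[
\xi_y=Q\cdot\one[\ell_y(g)=0]-1 .
\]
The vector $\xi$ dominates row $g$. Its coordinates have mean zero and are $2k$-wise independent, so in estimating $\E\ip p\xi^{2k}$ we may assume that they are fully independent.

Let $\xi'$ be an independent copy of $\xi$. The variables $\xi_y-\xi_y'$ are independent, symmetric and bounded by $Q$. Use Jensen's inequality, then condition on their absolute values and apply Fact~\ref{fact:khintchine}. This gives
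\[
\E\ip p\xi^{2k}\le\E\ip p{\xi-\xi'}^{2k}\le k^kQ^{2k}\|p\|_2^{2k}.
\]
By Corollary~\ref{cor:main}(b),
\[
\srank(A)\ge\Big(\frac N{kQ^2}\Big)^{k/(k+1)}\ge\frac1k\,N^{(k-2)/(k+1)}.
\]

\medskip\noindent
\textbf{VC dimension.} Let $I$ be a shattered set of columns. For each $y\in I$, some row $g$ has $\ell_y(g)\ne0$ and $\ell_{y'}(g)=0$ for all other $y'\in I$. So the functionals $\ell_y$, $y\in I$, are linearly independent, and $|I|\le D$.

\medskip\noindent
\textbf{Index.} We use a variant of the chain-height argument in \cite{FHV26}. For a nonempty face $F$ of $S(A)$, put
\[
U^+(F)=\operatorname{span}\{\ell_y:y^+\in F\},\qquad U^-(F)=\operatorname{span}\{\ell_y:y^-\in F\}.
\]
These two subspaces are different. Indeed, by symmetry we may assume that some row $g$ has $\ell_y(g)=0$ for all $y^+\in F$ and $\ell_y(g)\ne0$ for all $y^-\in F$. If $F$ contains a vertex $y^-$, then $\ell_y\in U^-(F)\setminus U^+(F)$. Otherwise $U^-(F)=0$ and $U^+(F)\ne0$.

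Let $\mathcal P$ be the poset of ordered pairs $(U,U')$ of distinct subspaces of the dual space, ordered by inclusion in both coordinates. Swapping the coordinates is an involution of $\mathcal P$. No chain contains both a pair and its swap, so the complex of chains is a free $\Z_2$-complex. Along a chain, $\dim U+\dim U'$ strictly increases and stays between $1$ and $2D-1$. Hence this complex has dimension at most $2D-2$.

The map $F\mapsto(U^+(F),U^-(F))$ is order-preserving and equivariant. Therefore
\[
\ind(S(A))\le2D-2<4k^2.\qedhere
\]
\end{proof}

\section{Concluding remarks and open questions}\label{sec:conclusion}

\paragraph{Square matrices.}
Corollary~\ref{cor:main} needs more rows than columns to improve on $\sqrt N$. Some row $a$ is dominated by $\xi$ with probability at least $1/M$, and on that event $\ip a\xi\ge N$. Taking $p=a$ shows that $\Lambda\ge\sqrt N\,M^{-1/q}$, so part (b) never gives more than $M^{2/(q+2)}\le\sqrt M$. The same choice of $p$ shows that part (a) is trivial when $M\le N$. So the next question needs a further idea.

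\begin{question}
Is there an explicit $N\times N$ sign matrix of sign-rank $N^{1-o(1)}$?
\end{question}

\paragraph{The logarithmic factors.}
A generator with seed length $O(\log N)$ and the tail bound of Lemma~\ref{lem:tail} would give sign-rank $\Omega(N/\log N)$ with polynomially many rows. The remaining factor $\log N$ comes from the union bound in Corollary~\ref{cor:main}(a), and it is lost even for fully independent signs.

\begin{question}
Suppose that the entries of a random row of $A$ are uniform and $(\log N)^C$-wise independent, for a large constant $C$. Must $\srank(A)=\Omega(N)$?
\end{question}

\paragraph{General threshold gates.}
As a matrix with $2^n$ columns, a threshold gate is a sum of $O(n)$ blocky matrices, one for each scale. This cancels the factor gained in Claim~\ref{clm:scales}. So Theorem~\ref{thm:circuit} does not improve on \cite{KW16} when general threshold gates are allowed on the bottom layer.

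\begin{question}
Does $G_n$ require depth-two threshold circuits with $n^{2-o(1)}$ gates?
\end{question}

\end{document}
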